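\documentclass[journal,twocolumn]{IEEEtran}

\usepackage[T1]{fontenc}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{braket}
\usepackage{url}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wt}{wt}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\rI}{\mathrm{I}}
\newcommand{\spn}[1]{\langle #1\rangle}

\begin{document}

\title{A Rate Gap for Magic State Distillation\\ at Arbitrarily Small Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no stabilizer protocol distills noisy $\rT$ states at a rate above $48/49$, however small the nonzero noise is.
The optimal rate is therefore discontinuous at zero noise, and magic has no analogue of the hashing protocol for entanglement.
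The bound allows adaptivity, arbitrary postselection and borrowed noiseless $\rT$ states, and the fidelity decays exponentially at any higher rate.
A gap of the same kind holds for every pure state with no nontrivial Pauli stabilizer.
The proof combines a puncturing lemma for binary linear codes with a cluster expansion.
\end{abstract}

\section{Introduction}

A fault-tolerant quantum computer stores its data in an error correcting code and computes on the data without decoding it.
Clifford gates and Pauli measurements are comparatively easy to protect in this way, but they are not universal.
The remaining gates are usually supplied by magic states, which are prepared with some noise and then purified by \emph{magic state distillation}~\cite{BK,BH}.
The tutorial of Nadkarni, Rengaswamy and Vasi\'c~\cite{tutorial} identifies this step as a major cost, and it closes with the problem of lowering the overhead of non-Clifford gates.
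Distillation with constant overhead is now known to be possible~\cite{WHY,SanJose}, so the question has become how small the constant can be.

Coding theory suggests an answer.
A fraction $p$ of bit errors can be removed with about $h(p)$ parity checks per bit, where $h$ is the binary entropy.
Hashing does the same for noisy Bell pairs~\cite{BDSW}.
In both cases the rate tends to $1$ as the noise vanishes.
To our knowledge, every earlier bound that applies to all distillation protocols allows magic states to behave in the same way.

In this article, we show that they do not.
For every positive error rate, any stabilizer protocol that purifies $\rT$ states must give up at least $1/49$ of them.
Roughly speaking, the reason is that $r$ Pauli checks can clean at most $49r$ inputs, whatever the weights of the checks.
We assume familiarity with binary linear codes and with the stabilizer formalism as presented in~\cite{tutorial}.
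Section~\ref{sec:basics} describes the setting, the earlier work and the results.
Section~\ref{sec:codes} proves a purely classical lemma, Section~\ref{sec:meas} applies it to stabilizer measurements, and Section~\ref{sec:bounds} derives the rate bounds.

\section{Basics of Magic State Distillation}
\label{sec:basics}

\subsection{Pauli operators and stabilizer codes}

We group the input qubits into \emph{sites} of $m$ qubits, one site for each magic state, and write $D=2^m$.
For $\rT$ states, $m=1$.
The single-qubit Pauli operators are labeled by
\begin{align}
\rI\mapsto 00,\quad \mathrm{X}\mapsto 10,\quad \mathrm{Y}\mapsto 01,\quad \mathrm{Z}\mapsto 11,
\label{eq:labels}
\end{align}
which is a linear change of the usual binary representation.
Thus a site carries $q=2m$ binary \emph{coordinates}.
For a binary vector $v$, let $E(v)$ be the tensor product of Pauli matrices with label $v$, and let $\wt(v)$ be the Hamming weight.
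We write $\supp v$ for the set of \emph{sites} on which $v$ is nonzero, and $|v|$ for the number of those sites.

A \emph{stabilizer projector with $r$ generators} is the projector onto a stabilizer code with $r\ge0$ independent generators.
It has the form
\begin{align}
\Pi=2^{-r}\sum_{v}\pm E(v),
\label{eq:proj}
\end{align}
where $v$ runs over a binary linear code of dimension $r$.

\subsection{Noisy magic states}

For a pure state $\psi=\ket{\psi}\bra{\psi}$ of one site, define
\begin{align}
\lambda(\psi)\coloneqq\max_{v\ne0}\big|\Tr[\psi E(v)]\big| .
\end{align}
We have $\lambda(\psi)<1$ exactly when $\psi$ has no nontrivial Pauli stabilizer.
The noisy inputs are copies of the depolarized state
\begin{align}
\rho=(1-\varepsilon)\,\psi+\varepsilon\,\frac{\rI}{D},\qquad 0<\varepsilon<1 .
\label{eq:dep}
\end{align}

The main example is $\ket{\rT}=(\ket0+e^{\mathrm{i}\pi/4}\ket1)/\sqrt2$.
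Its expectation values for $\mathrm{X},\mathrm{Y},\mathrm{Z}$ are $1/\sqrt2,1/\sqrt2,0$, so $\lambda=1/\sqrt2$.
With $\varepsilon=2p$, the state~\eqref{eq:dep} becomes
\begin{align}
\rho_p=(1-p)\ket{\rT}\bra{\rT}+p\,\mathrm{Z}\ket{\rT}\bra{\rT}\mathrm{Z}.
\end{align}
This is the standard noise model, since a Clifford twirl brings every state of fidelity $1-p$ to this form~\cite{BK}.
For $e\in\mathbb{F}_2^k$, the states $\ket{\rT_e}\coloneqq\bigotimes_j \mathrm{Z}^{e_j}\ket{\rT}$ form an orthonormal basis.

\subsection{Stabilizer protocols}

A distillation protocol may prepare stabilizer ancillas, apply Clifford gates, measure Pauli operators, toss coins, discard qubits and abort.
Each step may depend on all earlier outcomes.
We may assume that every discarded qubit is first measured.
Fixing all outcomes and coins then selects one Kraus operator $K$, called a \emph{branch}.
Each step maps stabilizer states to multiples of stabilizer states, also when it acts on part of a larger system.
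Hence the Choi vector $\sum_x\ket{x}\otimes K\ket{x}$ is a multiple of a stabilizer state.

We take this as the definition: a \emph{stabilizer protocol} is a trace-nonincreasing map whose Kraus operators have such Choi vectors.
The definition also covers all completely stabilizer-preserving channels~\cite{SC}.
The \emph{output} of a protocol is the normalized state conditioned on acceptance.
The acceptance probability only has to be nonzero.

The two marginals of a bipartite stabilizer state are proportional to stabilizer projectors of equal rank~\cite{Fattal}.
So every nonzero branch satisfies
\begin{align}
K^\dagger K=c\,\Pi,\qquad KK^\dagger=c\,\Pi',\qquad c>0,
\label{eq:branch}
\end{align}
for stabilizer projectors $\Pi$ and $\Pi'$.
If they have $r$ and $s$ generators, respectively, then equality of the ranks gives
\begin{align}
r=\#\{\text{input qubits}\}-\#\{\text{output qubits}\}+s .
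\label{eq:rs}
\end{align}
For any input $\varrho$, the operator $K\varrho K^\dagger$ is supported on the range of $\Pi'$ and has the same nonzero eigenvalues as $c\,\Pi\varrho\Pi$.
This reduction of protocols to code projections is well known~\cite{CB,BCHK,GM}.

\subsection{Distillation rates}

A rate $R$ is \emph{achievable} if stabilizer protocols can map $\rho^{\otimes n}$ to outputs whose fidelity with $\psi^{\otimes k}$ tends to $1$ as $n\to\infty$, with $k\ge Rn$.
We write $R_\psi(\varepsilon)$ for the supremum of achievable rates, and $R(p)$ in the case of $\rho_p$.
Doing nothing shows that $R(0)\ge1$.
The constructions of Wills, Hsieh and Yamasaki~\cite{WHY} and of San-Jos\'e~\cite{SanJose} show that $R(p)>0$ for small $p$.

Strong upper bounds are known when the protocol comes from a triorthogonal code.
For codes that detect one phase error, Nezami and Haah~\cite{NH} proved $n\ge2k$, and Li~\cite{YLi} and Lin~\cite{Lin} recently improved this to $n>3k$.
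These arguments rest on the parity conditions of the code, and they do not apply to general protocols.

Much less is known for general protocols.
Magic monotones bound the rate~\cite{Veitch,Seddon}, but these bounds tend to $1$ as $p\to0$.
An entropy bound for qutrit protocols appears in~\cite{LXWCL}.
Other results limit the order of error suppression~\cite{FL,GM,GYY}.
For instance, Balada Gaggioli and Mare\v{c}ek~\cite{GM} show that output error $O(p^d)$ on $k$ states requires $n\ge k+d-1$, which leaves room for $k/n\to1$.

Our main result excludes this at every block length.
It also lets the protocol borrow $b$ noiseless $\rT$ states, provided that it returns them.

\begin{theorem}
\label{thm:T}
Let $0<p<1/2$ and $b\ge0$.
Suppose that a stabilizer protocol maps $\rho_p^{\otimes n}\otimes\ket{\rT}\bra{\rT}^{\otimes b}$ to an output $\sigma$ on $k+b$ qubits, and put
\begin{align}
\eta\coloneqq\frac{p\,(49k-48n)}{3+310p}.
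\end{align}
Then the fidelity of $\sigma$ with $\ket{\rT}^{\otimes(k+b)}$ is at most $e^{-\eta}$.
The average single-qubit infidelity $\delta$ of $\sigma$ satisfies $(k+b)\,h(\delta)\ge\eta/\ln2$.
In particular, $R(p)\le48/49$ for every $p\in(0,1/2)$.
\end{theorem}

For $b=O(n)$, the statement about $\delta$ shows that the same rate bound holds if we only ask for a vanishing error per output qubit.
For a fixed protocol with $k>48n/49$, the theorem shows that the total output error is at least linear in $p$.

For other states, call a pair $(\alpha,\tau)$ with $0<\alpha<1$ and $\tau>0$ \emph{admissible} for $\psi$ if
\begin{align}
\lambda(\psi)\,e^{3\tau}\le\alpha^{q}\quad\text{and}\quad e^{2\tau}<D .
\label{eq:adm}
\end{align}
Such pairs exist whenever $\lambda(\psi)<1$.
Throughout, we write
\begin{align}
C\coloneqq\frac1\tau\ln\frac{3}{1-\alpha},\qquad \mu\coloneqq\alpha^qe^{-2\tau}.
\label{eq:Cmu}
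\end{align}

\begin{theorem}
\label{thm:gen}
If $(\alpha,\tau)$ is admissible for the $m$-qubit pure state $\psi$, then $R_\psi(\varepsilon)\le1-1/(mC)$ for every $\varepsilon\in(0,1)$.
At any fixed higher rate, the fidelity decays exponentially in $n$.
\end{theorem}

\section{Punctured Binary Codes}
\label{sec:codes}

The probability of a stabilizer outcome on a product state is a signed sum over the words of the code in~\eqref{eq:proj}.
To control cancellations in this sum, we need to know that few words interact with any given set of sites.
In this section, we show that this holds for every code once a number of sites proportional to its dimension has been deleted.

Puncturing a code so that its words can be counted is an idea from the code sparsification of Khanna, Putterman and Sudan~\cite{KPS}.
Choosing the exceptional set by testing it against a random subset is reminiscent of the matroid chain construction of Feldman, Svensson and Zenklusen~\cite{FSZ}.
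The estimate needed here is local and must not lose a factor $\log n$, so we prove it from the beginning.

\subsection{Separators and attached sets}

Let $V$ be a binary linear code on a set $N$ of sites, with parity check matrix $H$.
For a set $F$ of coordinates, let $V(F)$ be the subcode of words that vanish outside $F$, and let $\spn{F}$ be the span of the columns of $H$ indexed by $F$.
Define
\begin{align}
\nu(F)\coloneqq\dim V(F)=\#F-\dim\spn{F}.
\end{align}
We call $F$ \emph{independent} if $\nu(F)=0$.
In these notions a set of sites stands for the set of all its coordinates.
We write $|S|$ for a number of sites and $\#F$ for a number of coordinates.
The vector $v_S$ agrees with $v$ on $S$ and is zero elsewhere.

Two sets of sites are \emph{separated}, written $S\perp U$, if they are disjoint and $\spn S\cap\spn U=0$.
Equivalently, they are disjoint and $V(S\cup U)=V(S)\oplus V(U)$.
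A subset $Q\subseteq U$ is a \emph{separator} of $U$ if $Q\perp U\setminus Q$, i.e., if $v_Q\in V$ for all $v\in V(U)$.
The last description gives the following facts, which are standard in matroid theory.
\begin{enumerate}
\item Subsets of separated sets are separated.
\item The separators of $U$ are closed under complements, intersections and unions.
Hence they are exactly the unions of the minimal nonempty separators, which we call the \emph{components} of $U$.
\item If $Q$ is a separator of $U$, then the separators of $Q$ are the separators of $U$ that lie in $Q$.
\end{enumerate}
A set $U$ of sites is \emph{attached} to $S$ if it is disjoint from $S$ and no nonempty subset of $U$ is a separator of $S\cup U$.
The empty set is attached to every $S$.

As an example, take $q=1$, the repetition code of length $\ell\ge2$, and a single site $S$.
The sets attached to $S$ are the empty set and the complement of $S$.
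The sum in the next lemma is then $1+3\mu^{\ell-1}$.
A long word is harmless, whereas a short word has to be removed by puncturing.

\subsection{The puncturing lemma}

\begin{lemma}
\label{lem:punct}
Let $V_0$ be a binary linear code of dimension at most $r$ on $n$ sites, and let $0<\alpha<1$ and $\tau>0$.
There is a set $B$ of at most $Cr$ sites such that the code $V$ obtained by deleting $B$ satisfies
\begin{align}
\sum_{U\text{ attached to }S}\mu^{|U|}\,3^{\nu(S\cup U)}\le e^{\tau|S|}
\label{eq:count}
\end{align}
for every set $S$ of remaining sites.
\end{lemma}

\begin{IEEEproof}
Put $\beta=1-\alpha$.

\emph{Step 1: the choice of $B$.}
For a set $B$ of sites, let $V^B$ be $V_0$ punctured on $B$, and let $r_B$ be its dimension.
Form a random set $A$ by keeping each coordinate outside $B$ independently with probability $\alpha$.
Let $\pi(B)$ be the probability that $A$ is independent for $V^B$.
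This event occurs whenever $A$ misses a fixed information set, so $\pi(B)\ge\beta^{r_B}$.
Choose $B$ to minimize
\begin{align}
\Psi(B)\coloneqq e^{\tau|B|}\,(3/\beta)^{r_B}\,\pi(B).
\end{align}
Then $e^{\tau|B|}\le\Psi(B)\le\Psi(\emptyset)\le(3/\beta)^r$, so $|B|\le Cr$.

From now on, $V=V^B$.
For a set $S$ of remaining sites we have $r_{B\cup S}=r_B-\nu(S)$.
Thus $\Psi(B\cup S)\ge\Psi(B)$ reads
\begin{align}
\beta^{\nu(S)}\,\pi(B\cup S)\ge e^{-\tau|S|}\,3^{\nu(S)}\,\pi(B).
\label{eq:min}
\end{align}

\emph{Step 2: counting links.}
Fix $S$.
A \emph{link} of $S$ is an independent set $F$ of coordinates outside $S$ such that each coordinate of $F$ is nonzero in some word of $V(S\cup F)$.
The empty set is a link.
Let $\hat F$ be the set of sites that meet $F$.
We claim that
\begin{align}
\sum_{F\text{ link of }S}(\mu e^{\tau})^{|\hat F|}\,3^{\nu(S\cup\hat F)}\le e^{\tau|S|}.
\label{eq:links}
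\end{align}

Given a link $F$, put $S'=S\cup\hat F$.
Extend $F$ to a maximal independent subset $L_0$ of $S\cup F$, and extend $L_0$ to a maximal independent subset $L$ of $S'$.
Exactly $\nu(S')$ coordinates of $S'$ lie outside $L$.
Let $\mathcal{E}_F$ be the event that
\begin{enumerate}
\item[(a)] $F\subseteq A\cap S'\subseteq L$, and
\item[(b)] $A\setminus S'$ is independent for $V^{B\cup S'}$.
\end{enumerate}
The two conditions involve disjoint sets of coordinates, so
\begin{align}
\Pr[\mathcal{E}_F]=\alpha^{\#F}\,\beta^{\nu(S')}\,\pi(B\cup S').
\end{align}

Suppose that $\mathcal{E}_F$ occurs, and let $v\in V(A\cup S)$.
By (b), $v$ vanishes outside $S'$.
By (a), it then vanishes outside $S\cup L$.
The columns indexed by $L\setminus L_0$ are linearly independent modulo $\spn{L_0}=\spn{S\cup F}$, so $v$ also vanishes on $L\setminus L_0$.
Therefore $V(A\cup S)=V(S\cup F)$.
It follows that $F$ is the set of coordinates outside $S$ on which some word of $V(A\cup S)$ is nonzero.
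So $A$ determines $F$, and the events $\mathcal{E}_F$ are disjoint.

Moreover, on $\mathcal{E}_F$ a word of $V(A)$ vanishes outside the independent set $L$, and hence is zero.
Each $\mathcal{E}_F$ thus implies that $A$ is independent, and $\sum_F\Pr[\mathcal{E}_F]\le\pi(B)$.
Applying~\eqref{eq:min} to $S'$ and dividing by $\pi(B)>0$ gives
\begin{align}
\sum_F\alpha^{\#F}e^{-\tau(|S|+|\hat F|)}\,3^{\nu(S\cup\hat F)}\le1 .
\end{align}
Since $\#F\le q|\hat F|$ and $\alpha^qe^{-\tau}=\mu e^\tau$, this proves~\eqref{eq:links}.

\emph{Step 3: from links to attached sets.}
Let $U\ne\emptyset$ be attached to $S$.
The space $W=\spn S\cap\spn U$ is nonzero, because otherwise $U$ would be a separator of $S\cup U$.
Choose an inclusion-minimal set $F$ of coordinates of $U$ with $W\subseteq\spn F$.
It is nonempty and independent.
By minimality, each of its columns occurs in the expansion of some vector of $W\subseteq\spn S$.
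So $F$ is a link of $S$.

The set $U'=U\setminus\hat F$ is attached to $\hat F$.
To see this, suppose that $Q\subseteq U'$ is a separator of $U$, and let $v\in V(S\cup U)$.
Then $Hv_U=Hv_S\in W$, so there is a vector $f$ that vanishes outside $F$ and has $v_U+f\in V(U)$.
The restriction of this word to $Q$ is $v_Q$, so $v_Q\in V$.
Hence $Q$ is a separator of $S\cup U$, which forces $Q=\emptyset$.

Since $\spn S\cap\spn{\hat F}=W$, we also have
\begin{align}
\nu(S\cup U)&=\nu(S)+\nu(U)+\dim W\nonumber\\
&\le\nu(S\cup\hat F)+\nu(\hat F\cup U').
\end{align}

Let $g_\ell(S)$ be the sum in~\eqref{eq:count} restricted to $|U|\le\ell$.
We show by induction on $\ell$ that $g_\ell(S)\le e^{\tau|S|}$ for all $S$.
The value $g_0(S)=3^{\nu(S)}$ is the term $F=\emptyset$ of~\eqref{eq:links}.
For $\ell\ge1$, the pair $(F,U')$ determines $U$, so
\begin{align}
g_\ell(S)\le3^{\nu(S)}+\sum_{F\ne\emptyset}\mu^{|\hat F|}\,3^{\nu(S\cup\hat F)}\,g_{\ell-1}(\hat F).
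\end{align}
By the induction hypothesis, the right side is at most the sum in~\eqref{eq:links}.
\end{IEEEproof}

\section{Stabilizer Measurements on Noisy States}
\label{sec:meas}

We now show that a stabilizer projection cannot remove the noise from the sites outside $B$.
In the first two subsections, $V$ is a code on $N$ that satisfies~\eqref{eq:count}, and $\varrho=\bigotimes_{j\in N}\varrho_j$ is a product state.
We assume that every non-identity Pauli expectation of every $\varrho_j$ has modulus at most $\lambda$, where $\lambda e^\tau\le\mu$.
The operators $E(v)$ with $v\in V$ need not commute, because puncturing does not preserve commutation.

\subsection{Sums over codewords}

For a word $v\in V$ and a set $S$ of sites, define the operators
\begin{align}
w(v)\coloneqq\Tr[\varrho E(v)]\,E(v),\qquad
\Gamma_S\coloneqq\sum_{\substack{v\in V\\ \supp v\perp S}}w(v),
\end{align}
and let $\Gamma\coloneqq\Gamma_\emptyset$ be the full sum.
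Note that $\|w(v)\|\le\lambda^{|v|}$, and that $w(u+v)=w(u)w(v)$ when $u$ and $v$ have disjoint supports.
The next lemma compares $\Gamma_S$ with $\Gamma$.
Its proof adapts the Kirkwood--Salsburg method for polymer systems~\cite{GK}.

\begin{lemma}
\label{lem:KS}
For every set $S$ of sites and every vector $\xi$, we have $\|\Gamma_S\xi\|\le e^{\tau|S|}\,\|\Gamma\xi\|$.
\end{lemma}

\begin{IEEEproof}
For $u\in V$, define
\begin{align}
c_S(u)\coloneqq\sum_{Q}(-1)^{\mathrm{comp}(\supp u\setminus Q)}\,\mathbf{1}[Q\perp S],
\label{eq:c}
\end{align}
where $Q$ runs over the separators of $\supp u$ and $\mathrm{comp}$ counts components.
Inclusion--exclusion over the components of $\supp v$ gives
\begin{align}
\mathbf{1}[\supp v\perp S]=\sum_{Q\text{ separator of }\supp v}c_S(v_Q).
\end{align}
The map $(v,Q)\mapsto(v_Q,v+v_Q)$ is a bijection onto the pairs $(u,v')$ of words with $\supp u\perp\supp v'$.
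Therefore
\begin{align}
\Gamma_S=\sum_{u\in V}c_S(u)\,w(u)\,\Gamma_{\supp u}.
\label{eq:KS}
\end{align}

Next, $c_S(u)=0$ unless $U=\supp u\setminus S$ is attached to $S$.
Indeed, if $U$ is not attached, then some component $Q_0$ of $S\cup\supp u$ lies in $U$.
It is also a component of $\supp u$.
For each separator $Q$ of $\supp u$ that avoids $Q_0$, we have $Q_0\perp S\cup Q$.
Hence $Q\perp S$ holds if and only if $Q\cup Q_0\perp S$, and the terms of~\eqref{eq:c} cancel in pairs.

For fixed $U$, the sum of $|c_S(u)|$ over $u\in V(S\cup U)$ is at most the number of pairs $(u,Q)$.
This is at most the number of ordered pairs of words of $V(S\cup U)$ with disjoint supports.
Such a pair is determined by its values on an information set, where each coordinate takes one of the values $(0,0),(1,0),(0,1)$.
So there are at most $3^{\nu(S\cup U)}$ pairs.
Using $|u|\ge|U|$, $\lambda e^\tau\le\mu<1$ and~\eqref{eq:count}, we obtain
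\begin{align}
\sum_{u\in V}|c_S(u)|\,(\lambda e^\tau)^{|u|}\le e^{\tau|S|}.
\label{eq:csum}
\end{align}

Now put $\kappa=\max_Se^{-\tau|S|}\|\Gamma_S\xi\|$.
The word $u=0$ contributes $\Gamma$ to~\eqref{eq:KS} and contributes $1$ to~\eqref{eq:csum}.
Hence, for every $S$,
\begin{align}
\|\Gamma_S\xi\|\le\|\Gamma\xi\|+\kappa\,(e^{\tau|S|}-1).
\end{align}
If $S$ attains the maximum, then the left side equals $\kappa e^{\tau|S|}$, and so $\kappa\le\|\Gamma\xi\|$.
\end{IEEEproof}

\subsection{Changing the state on a set of sites}

In general, replacing maximally mixed sites by a pure state can raise the probability of an outcome by a factor $D$ per site.
For outcomes built from $V$, the factor is at most $e^{2\tau}$ per site, however unlikely the outcome is.

\begin{lemma}
\label{lem:compare}
Let $O\ge0$ be a linear combination of the operators $E(v)$, $v\in V$.
For every $J\subseteq N$ and every state $\phi$ of the sites in $J$,
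\begin{align}
\Tr\big[O\,(\phi\otimes\varrho_{N\setminus J})\big]\le e^{2\tau|J|}\,\Tr[O\varrho].
\end{align}
\end{lemma}

\begin{IEEEproof}
Define $w'$ and $\Gamma'$ like $w$ and $\Gamma$, with $\phi\otimes\varrho_{N\setminus J}$ in place of $\varrho$.
Given $v\in V$, let $Q$ be the union of the components of $J\cup\supp v$ that avoid $J$.
Put $v'=v_Q$ and $u=v+v'$.
Then $U=\supp u\setminus J$ is attached to $J$, and $\supp v'\perp J\cup U$.
Conversely, every pair of words with these two properties arises in this way from $v=u+v'$.
As $v'$ avoids $J\cup U$, we have $w'(v)=w'(u)w(v')$.
Therefore
\begin{align}
\Gamma'=\sum_{U\text{ attached to }J}\ \sum_{u:\ \supp u\setminus J=U}w'(u)\,\Gamma_{J\cup U}.
\end{align}
The inner sum has at most $2^{\nu(J\cup U)}$ terms, each with $\|w'(u)\|\le\lambda^{|U|}$.
Lemma~\ref{lem:KS} and~\eqref{eq:count} give, for all $\xi$,
\begin{align}
\|\Gamma'\xi\|&\le e^{\tau|J|}\sum_U(\lambda e^\tau)^{|U|}\,2^{\nu(J\cup U)}\,\|\Gamma\xi\|\nonumber\\
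&\le e^{2\tau|J|}\,\|\Gamma\xi\|.
\label{eq:norm}
\end{align}

Averaging $\varrho$ under conjugation by the Pauli operators that commute with all $E(v)$, $v\in V$, keeps exactly its Pauli components with labels in $V$.
The average is $D^{-|N|}\Gamma$, so $\Gamma\ge0$.
In the same way, $\Gamma'\ge0$.
Now~\eqref{eq:norm} says that $(\Gamma')^2\le e^{4\tau|J|}\Gamma^2$.
The square root is operator monotone, so $\Gamma'\le e^{2\tau|J|}\Gamma$.
Finally, $O$ has Pauli components only in $V$, so $\Tr[O\varrho]=D^{-|N|}\Tr[O\Gamma]$, and similarly for $\Gamma'$.
The claim follows from $O\ge0$.
\end{IEEEproof}

\subsection{Residual noise}

We can now bound the largest eigenvalue of the state after a stabilizer projection.
The projection may also act on auxiliary qubits in an arbitrary pure state.

\begin{proposition}
\label{prop:noise}
Let $(\alpha,\tau)$ be admissible for $\psi$, let $\rho$ be as in~\eqref{eq:dep}, and let $\chi$ be any pure state of auxiliary qubits.
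Put $z=e^{2\tau}/D<1$ and $\theta=\varepsilon/D$.
For every stabilizer projector $\Pi$ with $r$ generators, the operator $\Omega=\Pi(\rho^{\otimes n}\otimes\chi)\Pi$ satisfies
\begin{align}
\|\Omega\|\le e^{-(1-z)\theta\,(n-Cr)}\,\Tr\Omega .
\label{eq:noise}
\end{align}
\end{proposition}

\begin{IEEEproof}
Let $V_0$ be the code of $\Pi$ in~\eqref{eq:proj}, restricted to the $n$ noisy sites.
Take $B$ and $V$ from Lemma~\ref{lem:punct}, and let $N$ be the set of remaining sites, so that $|N|\ge n-Cr$.
The state of $B$ and the auxiliary qubits is a mixture of pure states $\omega$.
By the triangle inequality, it suffices to prove~\eqref{eq:noise} for each $\omega$ separately.

The operator $O=\bra{\omega}\Pi\ket{\omega}$ acts on $N$, is positive semidefinite, and is a combination of the $E(v)$ with $v\in V$.
For $J\subseteq N$, let $\varrho^J$ be the product state that is maximally mixed on $J$ and equals $\psi$ on the other sites of $N$.
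Put $\Omega_J=\Pi(\omega\otimes\varrho^J)\Pi$ and $f(J)=\Tr\Omega_J=\Tr[O\varrho^J]$.
The operator to be bounded is
\begin{align}
\Omega^\omega=\sum_{J\subseteq N}\varepsilon^{|J|}(1-\varepsilon)^{|N|-|J|}\,\Omega_J .
\end{align}

Let $G$ be the isometry $\ket{\phi}\mapsto\ket{\omega}\otimes\ket{\phi}\otimes\ket{\psi}^{\otimes(N\setminus J)}$ on the sites of $J$.
Then $\Omega_J=D^{-|J|}\Pi GG^\dagger\Pi$, which has the same norm as $D^{-|J|}G^\dagger\Pi G$.
Condition~\eqref{eq:adm} gives $\lambda(\psi)e^\tau\le\mu$, so Lemma~\ref{lem:compare} applies to $\varrho^J$ and yields
\begin{align}
\|\Omega_J\|&=D^{-|J|}\max_\phi\Tr\big[O\,(\phi\otimes\psi^{\otimes(N\setminus J)})\big]\nonumber\\
&\le z^{|J|}f(J).
\end{align}
With $a(J)=\varepsilon^{|J|}(1-\varepsilon)^{|N|-|J|}f(J)$, we thus have
\begin{align}
\|\Omega^\omega\|\le\sum_Jz^{|J|}a(J),\qquad\Tr\Omega^\omega=\sum_Ja(J).
\end{align}

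It remains to show that the projection cannot make small sets $J$ too likely.
Let $i\notin J$ and $J'=J\cup\{i\}$.
Since $\psi\le\rI$, we have $f(J)\le Df(J')$.
Hence $(1-\varepsilon)\,a(J')\ge\theta\,a(J)$.
As $\theta\le\varepsilon$, this implies $a(J')\ge\theta\,[a(J)+a(J')]$, and so
\begin{align}
a(J)+z\,a(J')\le\big(1-(1-z)\theta\big)\big[a(J)+a(J')\big].
\end{align}
The inequality survives if both weights are multiplied by the factors $z$ that belong to other sites.
Applying it to one site at a time, we get
\begin{align}
\sum_Jz^{|J|}a(J)\le\big(1-(1-z)\theta\big)^{|N|}\sum_Ja(J),
\end{align}
which proves~\eqref{eq:noise}.
\end{IEEEproof}

\section{Bounds on the Distillation Rate}
\label{sec:bounds}

Proposition~\ref{prop:noise} shows that a branch with small $r$ has a mixed output.
By~\eqref{eq:rs}, a branch with large $r$ and many outputs has large $s$, so its output lies in a stabilizer code with many checks.
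Neither kind of output is close to a product of magic states.

\subsection{Overlap with a stabilizer code}

The following elementary estimate extends the known stabilizer fidelity of $\ket{\rT}^{\otimes k}$~\cite{Bravyi19} to codes.
Overlaps of the target with stabilizer codes are used in a similar way in~\cite{LXWCL}.

\begin{lemma}
\label{lem:overlap}
Let $0\le t\le1$, and suppose that $|\bra{\Phi}E(v)\ket{\Phi}|\le t^{\wt(v)}$ for all $v$.
If $\Pi'$ is a stabilizer projector with $s$ generators, then $\bra{\Phi}\Pi'\ket{\Phi}\le\big((1+t)/2\big)^s$.
\end{lemma}

\begin{IEEEproof}
Expand $\Pi'$ as in~\eqref{eq:proj}, and restrict each word to an information set.
This does not increase weights, so the overlap is at most $2^{-s}\sum_{x\in\mathbb{F}_2^s}t^{\wt(x)}$.
\end{IEEEproof}

With the labels~\eqref{eq:labels}, every state $\ket{\rT_e}$ satisfies the hypothesis with $t=1/\sqrt2$.
Hence
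\begin{align}
\bra{\rT_e}\Pi'\ket{\rT_e}\le\cos^{2s}(\pi/8)\le e^{-0.1583\,s}.
\label{eq:Toverlap}
\end{align}
Since $s\ge k-n$ by~\eqref{eq:rs}, this also shows that $R(0)=1$.
A general state $\psi^{\otimes k}$ satisfies the hypothesis with $t=\lambda(\psi)^{1/q}$, because $\wt(v)\le q|v|$.

\subsection{$\rT$ states}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:T}]
Here $q=D=2$ and $\theta=p$.
Take $\alpha=0.97$ and $\tau=0.095$.
Then $e^{3\tau}/\sqrt2<0.9403<0.9409=\alpha^2$ and $z=e^{0.19}/2<2/3$, so the pair is admissible.
Also, $C=\ln(100)/0.095<49$.

Consider a branch that occurs with nonzero probability, and let $\sigma_K$ be its normalized output.
By~\eqref{eq:rs}, $r=n-k+s$.
Fix $e$ and write $\bra{\rT_e}\sigma_K\ket{\rT_e}=e^{-x}$, where $x\in[0,\infty]$.
This quantity is at most $\|\sigma_K\|$.
By~\eqref{eq:branch} and Proposition~\ref{prop:noise}, with $\chi$ the borrowed states,
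\begin{align}
x\ge\frac p3\,(n-49r)=\frac p3\,(49k-48n-49s).
\end{align}
(If the right side is negative, the inequality is trivial.)
Since $\sigma_K\le\Pi'$, the bound~\eqref{eq:Toverlap} gives $x\ge0.1583\,s$, and so $49s\le310x$.
Together,
\begin{align}
49k-48n\le(3/p+310)\,x ,
\end{align}
i.e., $x\ge\eta$.
The output $\sigma$ is a convex combination of the states $\sigma_K$, so
\begin{align}
\bra{\rT_e}\sigma\ket{\rT_e}\le e^{-\eta}\quad\text{for every }e .
\end{align}

The case $e=0$ is the fidelity bound.
Now measure $\sigma$ in the basis $\{\ket{\rT_e}\}$.
The outcome has Shannon entropy at least $\eta/\ln2$ bits.
Its $j$th bit equals $1$ with probability equal to the infidelity of qubit $j$.
By subadditivity and the concavity of $h$, the entropy is at most $(k+b)h(\delta)$.
Finally, $\eta$ grows linearly in $n$ at any fixed rate above $48/49$.
\end{IEEEproof}

\subsection{Other magic states}

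\begin{IEEEproof}[Proof of Theorem~\ref{thm:gen}]
Now $r=m(n-k)+s$.
Let $e^{-x}$ be the fidelity of the output of a branch with $\psi^{\otimes k}$.
Put $c_1=(1-z)\theta$ and $c_2=\ln\big(2/(1+\lambda(\psi)^{1/q})\big)$, which are both positive.
Proposition~\ref{prop:noise} and Lemma~\ref{lem:overlap} give $x\ge c_1(n-Cr)$ and $x\ge c_2s$.
Hence
\begin{align}
n-mC(n-k)\le\Big(\frac1{c_1}+\frac C{c_2}\Big)x .
\end{align}
The left side grows linearly in $n$ at any fixed rate above $1-1/(mC)$.
Averaging over the branches completes the proof.
\end{IEEEproof}

As an example, consider the three-qubit state $\mathrm{CCZ}\ket{+}^{\otimes3}$.
Its non-identity Pauli expectations have modulus $0$ or $1/2$, so $\lambda=1/2$.
The pair $\alpha=0.985$, $\tau=0.2$ is admissible, because $e^{0.6}/2<0.912<\alpha^6$.
It gives $3C=15\ln200<80$.
Thus depolarized $\mathrm{CCZ}$ states cannot be purified at a rate above $79/80$.

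\subsection{Comparison with magic monotones}

Let $M(\rho)$ be the regularized relative entropy of magic, i.e., the limit of $\frac1n\min_\zeta D_{\rm rel}(\rho^{\otimes n}\|\zeta)$ over mixtures $\zeta$ of stabilizer states.
For deterministic protocols, the standard upper bound on the rate is $M(\rho_p)/M(\rho_0)$~\cite{Veitch}.
The bound from the generalized robustness~\cite{Seddon} is no smaller.

Put $M_0=-\log_2\cos^2(\pi/8)\approx0.228$.
By~\eqref{eq:Toverlap} with $s=n$, every $\zeta$ has $\bra{\rT_e}\zeta\ket{\rT_e}\le2^{-nM_0}$.
Measuring in the basis $\{\ket{\rT_e}\}$ therefore gives $M(\rho_p)\ge M_0-h(p)$.
The equal mixture of the $+1$ eigenstates of $\mathrm{X}$ and $\mathrm{Y}$ gives $M(\rho_0)\le M_0$.
So
\begin{align}
\frac{M(\rho_p)}{M(\rho_0)}\ge1-\frac{h(p)}{M_0},
\label{eq:monotone}
\end{align}
which exceeds $48/49$ for all $p\le3\times10^{-4}$.
Theorem~\ref{thm:T} is strictly stronger throughout this range, whereas the monotone bounds remain better at large noise.
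No upper bound that is continuous at $p=0$ can imply the theorem, since $R(0)=1$.

By the generalized quantum Stein's lemma, the ratio in~\eqref{eq:monotone} is the optimal rate when all asymptotically resource non-generating operations are allowed~\cite{HY,Lami}.
As $p\to0$, those operations approach rate $1$, while stabilizer protocols and completely stabilizer-preserving channels stay at or below $48/49$.
A discontinuity at pure states is also known for coherence under strictly incoherent operations~\cite{LRA}, where the rate drops to zero.
For $\rT$ states it drops but stays positive.

\section{Conclusion}

We have shown that purifying magic states costs a fixed fraction of the inputs at every nonzero noise level, for all stabilizer protocols.
The constant $48/49$ is unlikely to be sharp.
Triorthogonal codes cannot exceed rate $1/3$, and we have not determined where $\lim_{p\to0^+}R(p)$ lies in the interval $(0,48/49]$.
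The constant comes from counting codewords in Lemma~\ref{lem:punct}, so a better count for binary linear codes would directly improve the bound.

\begin{thebibliography}{99}

\bibitem{BK} S. Bravyi and A. Kitaev, ``Universal quantum computation with ideal Clifford gates and noisy ancillas,'' \emph{Phys. Rev. A}, vol.~71, 022316, 2005.

\bibitem{BH} S. Bravyi and J. Haah, ``Magic-state distillation with low overhead,'' \emph{Phys. Rev. A}, vol.~86, 052329, 2012.

\bibitem{tutorial} P. J. Nadkarni, N. Rengaswamy, and B. Vasi\'c, ``Tutorial on quantum error correction for 2024 Quantum Information Knowledge (QuIK) workshop,'' arXiv:2407.12737.

\bibitem{WHY} A. Wills, M.-H. Hsieh, and H. Yamasaki, ``Constant-overhead magic state distillation,'' \emph{Nature Physics}, vol.~21, p.~1842, 2025.

\bibitem{SanJose} R. San-Jos\'e, ``Asymptotically good binary triorthogonal codes and higher-level transversal gates,'' arXiv:2609.08203.

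\bibitem{BDSW} C. H. Bennett, D. P. DiVincenzo, J. A. Smolin, and W. K. Wootters, ``Mixed-state entanglement and quantum error correction,'' \emph{Phys. Rev. A}, vol.~54, p.~3824, 1996.

\bibitem{SC} J. R. Seddon and E. T. Campbell, ``Quantifying magic for multi-qubit operations,'' \emph{Proc. R. Soc. A}, vol.~475, 20190251, 2019.

\bibitem{Fattal} D. Fattal, T. S. Cubitt, Y. Yamamoto, S. Bravyi, and I. L. Chuang, ``Entanglement in the stabilizer formalism,'' arXiv:quant-ph/0406168.

\bibitem{CB} E. T. Campbell and D. E. Browne, ``On the structure of protocols for magic state distillation,'' in \emph{Theory of Quantum Computation, Communication, and Cryptography}, 2009.

\bibitem{BCHK} M. Beverland, E. Campbell, M. Howard, and V. Kliuchnikov, ``Lower bounds on the non-Clifford resources for quantum computations,'' \emph{Quantum Sci. Technol.}, vol.~5, 035009, 2020.

\bibitem{GM} L. Balada Gaggioli and J. Mare\v{c}ek, ``The limits of magic-state distillation,'' arXiv:2610.31115.

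\bibitem{NH} S. Nezami and J. Haah, ``Classification of small triorthogonal codes,'' \emph{Phys. Rev. A}, vol.~106, 012437, 2022.

\bibitem{YLi} Y. Li, ``The exact minimum length of triorthogonal codes,'' Zenodo, 2026, doi:10.5281/zenodo.25186619, as reported in~\cite{Lin}.

\bibitem{Lin} P. Lin, ``A lower bound on the length of binary triorthogonal codes via classical redundancy,'' arXiv:2612.41005.

\bibitem{Veitch} V. Veitch, S. A. H. Mousavian, D. Gottesman, and J. Emerson, ``The resource theory of stabilizer quantum computation,'' \emph{New J. Phys.}, vol.~16, 013009, 2014.

\bibitem{Seddon} J. R. Seddon, B. Regula, H. Pashayan, Y. Ouyang, and E. T. Campbell, ``Quantifying quantum speedups: Improved classical simulation from tighter magic monotones,'' \emph{PRX Quantum}, vol.~2, 010345, 2021.

\bibitem{LXWCL} J. Li, W. Xie, J. Wu, H. Chen, and X.-Y. Li, ``Magic manipulation of random states: From irreversibility to reversibility,'' arXiv:2611.41074.

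\bibitem{FL} K. Fang and Z.-W. Liu, ``No-go theorems for quantum resource purification,'' \emph{Phys. Rev. Lett.}, vol.~125, 060405, 2020.

\bibitem{GYY} J. Gao, X. Yuan, and Y. Yao, ``Tight bounds for magic T-state preparation,'' arXiv:2612.10263.

\bibitem{KPS} S. Khanna, A. Putterman, and M. Sudan, ``Code sparsification and its applications,'' in \emph{Proc. ACM-SIAM Symp. Discrete Algorithms}, 2024.

\bibitem{FSZ} M. Feldman, O. Svensson, and R. Zenklusen, ``Online contention resolution schemes,'' in \emph{Proc. ACM-SIAM Symp. Discrete Algorithms}, 2016.

\bibitem{GK} C. Gruber and H. Kunz, ``General properties of polymer systems,'' \emph{Commun. Math. Phys.}, vol.~22, p.~133, 1971.

\bibitem{Bravyi19} S. Bravyi, D. Browne, P. Calpin, E. Campbell, D. Gosset, and M. Howard, ``Simulation of quantum circuits by low-rank stabilizer decompositions,'' \emph{Quantum}, vol.~3, p.~181, 2019.

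\bibitem{HY} M. Hayashi and H. Yamasaki, ``Generalized quantum Stein's lemma and second law of quantum resource theories,'' arXiv:2408.02722.

\bibitem{Lami} L. Lami, ``A solution of the generalised quantum Stein's lemma,'' arXiv:2408.06410.

\bibitem{LRA} L. Lami, B. Regula, and G. Adesso, ``Generic bound coherence under strictly incoherent operations,'' \emph{Phys. Rev. Lett.}, vol.~122, 150402, 2019.

\end{thebibliography}

\end{document}
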